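\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\p}{\partial}
\newcommand{\va}{\varphi}
\newcommand{\D}{\Delta}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nodal Domains of Analytic Dirichlet-to-Neumann Maps]{On the Failure of Asymptotic Nodal Domain Estimates for Real Analytic Dirichlet-to-Neumann Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no asymptotic form of Courant's theorem holds for the Dirichlet-to-Neumann map, even in the real analytic category. Given any sequence $(N_k)$ and any $d\geq 4$, we construct a real analytic metric on a compact $d$-dimensional cylinder whose $k$-th Dirichlet-to-Neumann eigenfunction has at least $N_k$ nodal domains for infinitely many $k$. This disproves a conjecture of Hassannezhad and Sher and gives a negative answer to the asymptotic version of a question of Girouard and Polterovich. With an analytic drift the same happens for $d=3$. Both statements follow from a result on generic analytic potentials for generalized Dirichlet-to-Neumann maps of any order $2s\in(0,2)$. Its proof rests on the construction of eigenfunctions of arbitrarily high energy which have an exact double zero along a hypersurface of the boundary.
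\end{abstract}
\keywords{Dirichlet-to-Neumann map, Steklov problem, fractional Schr\"odinger equations, nodal domains, Courant's theorem}
\subjclass[2020]{58J50, 35P20, 35R11}

\maketitle
\tableofcontents

\section{Introduction}

How far do the eigenfunctions of an analytic nonlocal operator resemble polynomials? We study this question for the Dirichlet-to-Neumann map of a compact, $d$-dimensional Riemannian manifold $(\Omega,g)$ with boundary $M$. Its eigenfunctions $w_1,w_2,\dots$ are the boundary values of the solutions of the Steklov problem
\begin{equation}
\label{eq:Steklov}
\begin{split}
\D_g u&=0 \mbox{ in } \Omega,\\
\p_\nu u&=\sigma u \mbox{ on } M,
\end{split}
\end{equation}
with eigenvalues $0=\sigma_1<\sigma_2\leq\dots$. A nodal domain of $w_k$ is a component of $\{w_k\neq0\}\subset M$. We write $\mathcal N(w_k)$ for the number of these components.

For a polynomial of degree $\sigma$ in $d-1$ variables, the order of vanishing and the local measure of the zero set are $O(\sigma)$, and the number of nodal domains is $O(\sigma^{d-1})$. Laplace eigenfunctions of frequency $\sigma$ on an analytic manifold have all three properties, by the theorems of Donnelly and Fefferman \cite{DF} and of Courant. For the nodal measure, smoothness of the metric is not enough \cite{OA}.

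The first two properties persist for analytic Dirichlet-to-Neumann maps. Following work of Bellov\'a and Lin \cite{BL}, the sharp upper bound on the nodal measure was found by Zelditch \cite{Zel}. R\"uland \cite{Rue} proved the optimal bounds on the vanishing order and on the nodal measure for the generalized maps which arise from the Caffarelli--Silvestre extension \cite{CaS}. By Weyl's law, the third property amounts to
\begin{equation}
\label{eq:Courant}
\mathcal N(w_k)=O(k) \mbox{ as } k\rightarrow\infty .
\end{equation}
We prove that (\ref{eq:Courant}) is false for analytic metrics, and that it stays false if $k$ is replaced by any function of $k$.

\subsection{The Main Results}

Courant's argument bounds the number of nodal domains of $u$ in $\Omega$. On surfaces this also controls $\mathcal N(w_k)$, see \cite{AM}, \cite{GP}, but in higher dimensions it does not. The problem of estimating $\mathcal N(w_k)$ is \cite[Open Problem 9]{GP}, where evidence for a linear bound is given, and \cite[Open Question 10.14]{CGGS}. Hassannezhad and Sher \cite[Conjectures 1.4 and 1.7]{HS} conjectured that
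\[
\limsup_{k\rightarrow\infty}\frac{\mathcal N(w_k)}{k}\leq1,
\]
with strict inequality for $d\geq3$, and observed that this is true for balls and product cylinders.

Two earlier results are closest to ours. Buhovsky et al.\ \cite{BPP} proved (\ref{eq:Courant}) for the number of those nodal domains on which the normalized eigenfunction exceeds a fixed threshold. Enciso, Pistoia and Provenzano \cite{EPP} showed that any \emph{finite} number of eigenfunctions can be given many nodal domains by a suitable choice of the metric. As they point out, this leaves the asymptotic question for a fixed metric open.

We first consider Schr\"odinger operators built from a generalized Dirichlet-to-Neumann map. Let $s\in(0,1)$, $\T^n=(\R/2\pi\Z)^n$ and $a(t)=\min\{t,L-t\}^{1-2s}$. The boundary $M$ of $\T^n\times[0,L]$ consists of $M_1=\{t=0\}$ and $M_2=\{t=L\}$. For $w\in H^s(M)$ we set
\begin{equation}
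\label{eq:GDN}
\Lambda w:=c_s\lim a\,\p_\nu\bar w,\quad\mbox{where } \nabla\cdot a\nabla\bar w=0 \mbox{ in }\T^n\times(0,L),\quad \bar w=w\mbox{ on }M.
\end{equation}
The limit is taken at $M$, and $c_s=2^{2s-1}\Gamma(s)/\Gamma(1-s)$. For $s=\frac12$ this is the Dirichlet-to-Neumann map of the flat cylinder. Let $X$ be the Banach space of real functions $V$ on $M$ which satisfy $\sum_{\xi\in\Z^n}e^{|\xi|}|\hat V(\xi)|<\infty$ on both components. All elements of $X$ are real analytic.

\begin{prop}[Nodal domains for analytic potentials]
\label{prop:main}
Let $n\geq2$, $s\in(0,1)$ and $L\geq50n$. Let $F:\R\rightarrow\R$ be any continuous function. Then for all $V$ in a dense $G_\delta$ subset of $X$ the operator $\Lambda+V$ has arbitrarily large simple eigenvalues $\lambda$ whose eigenfunctions $w$ satisfy
\[
\mathcal N(w)>F(\lambda).
\]
\end{prop}

For $s=\frac12$ the potential can be absorbed into the geometry.

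\begin{cor}[Steklov eigenfunctions]
\label{cor:Steklov}
Let $(N_k)_{k\in\N}$ be any sequence of integers, and let $\Omega=\T^{d-1}\times[0,L]$ with $L\geq 50d$.
\begin{itemize}
\item[(i)] If $d\geq4$, there is a real analytic metric $g$ on $\Omega$ such that, for infinitely many $k$, the eigenvalue $\sigma_k$ of (\ref{eq:Steklov}) is simple and
\[
\mathcal N(w_k)\geq N_k.
\]
\item[(ii)] If $d\geq3$, the same conclusion holds for the self-adjoint problem $\D u+\nabla\phi\cdot\nabla u=0$, $\p_\nu u=\sigma u$ on the flat cylinder, with a suitable real analytic function $\phi$.
\end{itemize}
The metric may be chosen arbitrarily close to the flat one, and $\phi$ arbitrarily close to zero, uniformly on a fixed complex neighbourhood of $\Omega$.
\end{cor}

The proof gives the same lower bounds for the number of components of the nodal set. The conclusion is reminiscent of the failure of the transcendental B\'ezout estimate \cite{CoS}: the growth of an analytic function controls the volume of its zero set, but does not control counting problems.

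\begin{rmk}
The boundary in our examples has two components, and the proof uses this. We do not settle the analytic problem for connected boundaries, for Euclidean domains, or for three-dimensional manifolds without drift.
\end{rmk}

Let us describe the argument. Write $x=(x',y)\in\T^{n-1}\times\T$. A function which behaves like $y^2$ near $\{y=0\}$ acquires $N$ nodal domains when $\epsilon\cos(Nx_1)$ is added, however small $\epsilon>0$ is. Buhovsky, Logunov and Sodin \cite{BLS} broke up degenerate critical curves in a similar way to produce many critical points for smooth metrics. For analytic coefficients there are two obstacles. A perturbation of frequency $N$ is exponentially small in $N$, and $N$ is arbitrarily large compared with the eigenvalue, so the degeneracy has to be \emph{exact}. Moreover, perturbations cannot be localized, so each of them affects all later eigenfunctions. Our key statement is that exact degeneracies are nevertheless dense.

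\begin{prop}[Double zeros at high energy]
\label{prop:double}
Let $n,s,L$ be as in Proposition \ref{prop:main} and let $\lambda_0>0$. Then for a dense set of $V\in X$ the operator $\Lambda+V$ has an eigenfunction $w$ with eigenvalue $\lambda>\lambda_0$ such that
\[
w=(1-\cos y)\,H \mbox{ on } M_2,
\]
where $H$ is real analytic and strictly positive.
\end{prop}

Section \ref{sec:lin} contains the linear estimates behind this result, and Section \ref{sec:double} its proof. In Section \ref{sec:nodal} we break up the double zero and deduce Proposition \ref{prop:main} from Baire's theorem. Section \ref{sec:Stek} treats the Steklov problem. Two standard facts on $\Lambda$ are verified in the appendix.

\subsection{Motivation}

We identify a function on $M$ with the pair of its restrictions to $M_1$ and $M_2$. By separation of variables,
\begin{equation}
\label{eq:matrix}
\Lambda=\begin{pmatrix}A&-B\\-B&A\end{pmatrix},
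\end{equation}
where $A=A(|D|)$ and $B=B(|D|)$ are Fourier multipliers on $\T^n$. For $s=\frac12$ we have $A(r)=r\coth(Lr)$ and $B(r)=r/\sinh(Lr)$. For every $s$, the function $A$ is strictly increasing and
\begin{equation}
\label{eq:symbol}
B(|\xi|)>0,\qquad \big|A(|\xi|)-|\xi|^{2s}\big|+B(|\xi|)\leq C(1+|\xi|)^2e^{-L|\xi|}\quad\mbox{for }\xi\in\Z^n,
\end{equation}
see Lemma \ref{lem:symbol}.

Consider a wave $\va$ of frequency $\tau$ on $M_1$. It reaches $M_2$ with an amplitude of about $e^{-L\tau}$. Low frequencies, in contrast, cross the cylinder with a loss which does not depend on $\tau$. A low frequency admixture of size $\delta\gg e^{-L\tau}$ is thus invisible on $M_1$ but determines the eigenfunction on $M_2$. This dominance of low modes away from the boundary was used by Bruno and Galkowski \cite{BG} for interior nodal sets in the plane.

We generate the admixture by a perturbation $\delta p$ of the potential on $M_1$. If $p$ also oscillates at frequency $\tau$, then the product $p\va$ has a low frequency part. We show that this part can be prescribed at the cost of a factor $e^{11n\tau}$ in the analytic norm of $p$. The exponent depends neither on $L$ nor on the potential which is being perturbed. For large $L$ there is therefore room for a choice of $\delta$ which makes $\delta p$ small and $\va$ negligible on $M_2$. The remaining error on $M_2$ is removed exactly, by a division.

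\subsection{Notation}

\begin{itemize}
\item The measure on $\T^n$ has total mass one. We put $\omega:=1-\cos y$.
\item For $r\geq0$ let $\A_r$ be the Banach algebra of real functions on $\T^n$ with $\|f\|_r:=\sum_\xi e^{r|\xi|}|\hat f(\xi)|<\infty$. Thus $X=\A_1\times\A_1$, and we write $V=(V_1,V_2)$. Lebesgue norms always carry the subscript $L^p$.
\item $P_R$ is the projection onto the frequencies $|\xi|\leq R$, and $\mathcal T_R$ is the space of real trigonometric polynomials with these frequencies. We have
\begin{equation}
\label{eq:count}
\|P_Rf\|_{L^2}\leq(2R+1)^{\frac n2}\|f\|_{L^1},\qquad \|P_Rf\|_1\leq(2R+1)^{\frac n2}e^R\|f\|_{L^2}.
\end{equation}
\item If a positive weight satisfies $m(\xi)\leq e^{\beta|\xi-\xi'|}m(\xi')$, then Young's inequality gives
\begin{equation}
\label{eq:Young}
\|m(D)(V_1f)\|_{L^2}\leq\|V_1\|_\beta\|m(D)f\|_{L^2}.
\end{equation}
The same holds with $\|\cdot\|_0$ in place of $\|\cdot\|_{L^2}$.
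\end{itemize}

\section{Linear Estimates: Localization, Solvability and Division}
\label{sec:lin}

In this section and the next one, $V_1$ and $V_2$ are fixed real \emph{trigonometric polynomials}. The operator $A+V_1$ on $L^2(\T^n)$ is self-adjoint and bounded below, and it has compact resolvent. We let $\va$ be a real eigenfunction and write
\[
T\va=0,\qquad T:=A+V_1-\lambda,\qquad \lambda=\tau^{2s},\qquad \|\va\|_{L^2}=1,\qquad Q:=1-P_{2\tau}.
\]
All statements hold for sufficiently large $\tau$. The threshold and the constants $c,C>0$ may depend on $n,s,L,V_1,V_2$. The rates in the exponents are explicit.

\subsection{Frequency Localization}

Let $\rho(\xi):=\dist(|\xi|,[\frac34\tau,\frac54\tau])$. By (\ref{eq:symbol}),
\begin{equation}
\label{eq:ell}
|A(|\xi|)-\lambda|\geq c\lambda\quad\mbox{if }\rho(\xi)>0 .
\end{equation}
Since $\|V_1\|_\beta$ is finite for every $\beta$, an argument of Combes--Thomas type \cite{CT} gives decay at any exponential rate.

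\begin{lem}[Localization]
\label{lem:loc}
For every $\beta>0$ and $\tau\geq\tau_0(\beta)$ we have $\|e^{\beta\rho(D)}\va\|_{L^2}\leq2$. In particular, for large $\tau$,
\begin{equation}
\label{eq:loc}
\|Q\va\|_{L^2}\leq2e^{-9n\tau},\qquad\|\va\|_1\leq e^{2\tau},\qquad\|B\va\|_3\leq e^{-\frac{L\tau}{2}}.
\end{equation}
\end{lem}

\begin{proof}
Let $m:=e^{\beta\min\{\rho,K\}}$ with $K>0$. On $\{\rho=0\}$ this weight equals one. On $\{\rho>0\}$ we use $(A-\lambda)\va=-V_1\va$, (\ref{eq:ell}) and (\ref{eq:Young}). This gives
\[
\|m(D)\va\|_{L^2}\leq1+\frac{\|V_1\|_\beta}{c\lambda}\|m(D)\va\|_{L^2}.
\]
We absorb the last term and let $K\rightarrow\infty$.

The first bound in (\ref{eq:loc}) follows with $\beta=12n$, since $\rho\geq\frac34\tau$ for $|\xi|>2\tau$. With $\beta=2$, the Cauchy--Schwarz inequality gives $\|\va\|_1\leq C\tau^{n/2}e^{5\tau/4}$. Finally, $|\xi|+\rho(\xi)\geq\frac34\tau$ for all $\xi$, so that
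\[
B(|\xi|)e^{3|\xi|-L\rho(\xi)}\leq C(1+|\xi|)^2e^{-|\xi|}e^{-\frac34(L-4)\tau}.
\]
Taking $\beta=L$ and using the Cauchy--Schwarz inequality again, we obtain the third bound.
\end{proof}

\subsection{Solvability with a Universal Exponential Loss}

We know nothing about the gaps in the spectrum of $A+V_1$, so we cannot use a resolvent bound for $T$. Instead, all frequencies up to $2\tau$ are handled by changing the potential.

We need an inequality of Mahler \cite{Mah}. Let $f$ be a polynomial in $n$ variables of degree at most $m$ in each of them. Then the sum of the moduli of its coefficients is at most $2^{nm}\mathfrak M(f)$, where $\mathfrak M(f):=\exp\int_{\T^n}\log|f(e^{ix_1},\dots,e^{ix_n})|\,dx$. Up to a monomial factor, an element of $\mathcal T_R$ is such a polynomial with $m\leq2R$. As $\mathfrak M$ is multiplicative and $\mathfrak M(f)\leq\|f\|_{L^2}$, it follows that
\begin{equation}
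\label{eq:Mahler}
\|ff'\|_{L^2}\geq2^{-2n(R+R')}\|f\|_{L^2}\|f'\|_{L^2}\quad\mbox{for } f\in\mathcal T_R,\ f'\in\mathcal T_{R'}.
\end{equation}

\begin{lem}[Solvability]
\label{lem:solve}
There is a linear map $\mathcal R:\A_1\rightarrow Q\A_1\times\A_1$ such that $(z,p)=\mathcal Rf$ satisfies
\[
Tz+p\va=f,\qquad\|z\|_1+\|p\|_1\leq e^{11n\tau}\|f\|_1 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: High frequencies.} Set
\[
\G_0:=(A-\lambda)^{-1}Q,\qquad\G:=\sum_{j\geq0}(-\G_0V_1)^j\G_0 .
\]
By (\ref{eq:ell}) and (\ref{eq:Young}), the series converges and has operator norm at most $C/\lambda$ with respect to each of the norms
\[
\|f\|_{L^2},\qquad\|f\|_1,\qquad\|e^{12n|D|}f\|_{L^2}.
\]
The operator $\G$ is symmetric on $L^2$, and $Q\G=\G$, $QT\G=Q$. Hence
\begin{equation}
\label{eq:Pi}
T\G=1-\Pi,\quad\mbox{where }\Pi:=P_{2\tau}(1-V_1\G)\mbox{ and }\|\Pi\|_{L^2\rightarrow L^2}\leq2.
\end{equation}

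\emph{Step 2: Low frequencies.} Consider the map
\[
J:\mathcal T_{5\tau}\rightarrow\mathcal T_{2\tau},\qquad Jp:=\Pi(p\va).
\]
Its $L^2$ adjoint is $J^*\psi=P_{5\tau}(\va\tilde\psi)$, where $\tilde\psi:=\psi-\G V_1\psi$. Let $\psi\in\mathcal T_{2\tau}$ with $\|\psi\|_{L^2}=1$. Step 1 yields
\[
P_{2\tau}\tilde\psi=\psi,\qquad\|\tilde\psi\|_{L^2}\leq2,\qquad\|e^{12n|D|}\tilde\psi\|_{L^2}\leq2e^{24n\tau}.
\]
In particular $\|(1-P_{3\tau})\tilde\psi\|_{L^2}\leq2e^{-12n\tau}$. The product $\pi:=(P_{2\tau}\va)(P_{3\tau}\tilde\psi)$ lies in $\mathcal T_{5\tau}$, and by (\ref{eq:loc}) it satisfies $\|\va\tilde\psi-\pi\|_{L^1}\leq6e^{-9n\tau}$. Its two factors have $L^2$ norms of at least $\frac12$ and $1$. Therefore (\ref{eq:Mahler}) and (\ref{eq:count}) imply
\[
\|J^*\psi\|_{L^2}\geq\tfrac12\,2^{-10n\tau}-6(10\tau+1)^{\frac n2}e^{-9n\tau}\geq e^{-7n\tau},
\]
where we used $2^{10}<e^7$. Thus $J^\dagger:=J^*(JJ^*)^{-1}$ is a right inverse of $J$ whose $L^2$ operator norm is at most $e^{7n\tau}$.

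\emph{Step 3: Conclusion.} Define $p:=J^\dagger\Pi f$ and $z:=\G(f-p\va)$. Then $\Pi(f-p\va)=0$, so (\ref{eq:Pi}) gives $Tz=f-p\va$. By (\ref{eq:count}) and (\ref{eq:loc}),
\[
\|p\|_1\leq2(10\tau+1)^{\frac n2}e^{(7n+5)\tau}\|f\|_1,\qquad\|z\|_1\leq\|f\|_1+e^{2\tau}\|p\|_1 .
\]
The claim follows because $7n+7<11n$ for $n\geq2$.
\end{proof}

\subsection{Division by a Double Zero}

The next lemma solves an equation for $A$ modulo multiples of $\omega$, with a solution which is itself a multiple of $\omega$. It does not involve $\tau$.

\begin{lem}[Division]
\label{lem:div}
There is a bounded linear map $\A_3\ni b\mapsto(h,q)\in\A_1\times\A_1$ such that
\[
A(\omega h)=b+\omega q .
\]
\end{lem}

\begin{proof}
\emph{Step 1: Matching the first order jet on $\{y=0\}$.} Let $A_j$ be the multiplier on $\T^{n-1}$ with symbol $A(\sqrt{|\eta|^2+j^2})$, $\eta\in\Z^{n-1}$. The symbols of $A_1-A_0$ and $A_2-A_1$ are positive, because $A$ is strictly increasing. By (\ref{eq:symbol}) they are comparable to $|\eta|^{2s-2}$ for large $\eta$. Hence they are bounded below by $c(1+|\eta|)^{-2}$. Put
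\[
h_0:=(A_0-A_1)^{-1}b(\cdot,0),\quad h_1:=(A_1-A_2)^{-1}\p_yb(\cdot,0),\quad h:=h_0+h_1\sin y .
\]
Then
\[
A(\omega h)=A_0h_0-(A_1h_0)\cos y+(A_1h_1)\sin y-\tfrac12(A_2h_1)\sin2y .
\]
Consequently $f:=A(\omega h)-b$ satisfies $f=\p_yf=0$ on $\{y=0\}$. All the operations above lose only powers of the frequency, so that $\|h\|_2+\|f\|_2\leq C\|b\|_3$.

\emph{Step 2: The quotient.} The vanishing of the jet means that $\sum_j\hat f(\eta,j)=\sum_jj\hat f(\eta,j)=0$ for each $\eta$. Thus $f=\omega q$ with
\[
q:=\sum_{\eta,j}\hat f(\eta,j)e^{i\eta\cdot x'}\chi_j(y),\qquad\chi_j(y):=\frac{e^{ijy}-1-ij\sin y}{1-\cos y}.
\]
The numerator of $\chi_j$ is a Laurent polynomial in $e^{iy}$ which vanishes to second order at $e^{iy}=1$. Hence $\chi_j$ is a trigonometric polynomial of degree at most $|j|$, and Taylor's formula gives $|\chi_j|\leq Cj^2$. It follows that $\|e^{i\eta\cdot x'}\chi_j\|_1\leq C|j|^3e^{|(\eta,j)|}$, and so $\|q\|_1\leq C\|f\|_2$.
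\end{proof}

\section{Construction of the Double Zero}
\label{sec:double}

\begin{proof}[Proof of Proposition \ref{prop:double}]
Pairs of trigonometric polynomials are dense in $X$. It therefore suffices to obtain the eigenfunction after a perturbation of $(V_1,V_2)$ which tends to zero in $X$ as $\tau\rightarrow\infty$. Its eigenvalue will be the number $\lambda=\tau^{2s}$ from Section \ref{sec:lin}.

\emph{Step 1: The ansatz.} Let
\[
\delta:=e^{-(22n+3)\tau},\qquad v:=B^{-1}(A+V_2-\lambda)\omega .
\]
Since $B>0$, the function $v$ is a well-defined trigonometric polynomial, and its degree is bounded independently of $\tau$. Hence $\|v\|_1\leq C\lambda$ and $\|Tv\|_1\leq C\lambda^2$. We work in the closed ball
\[
\mathcal B:=\{(z,p)\in Q\A_1\times\A_1:\ \|z\|_1+\|p\|_1\leq e^{(11n+1)\tau}\}.
\]
For $(z,p)\in\mathcal B$ put $b:=B(\delta^{-1}\va+z)$, and let $h=h(z)$ and $q=q(z)$ be the functions which Lemma \ref{lem:div} assigns to $b$. By (\ref{eq:symbol}),
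\begin{equation}
\label{eq:Bz}
\|Bz\|_3\leq e^{-L\tau}\|z\|_1\quad\mbox{for }z\in Q\A_1 .
\end{equation}
Together with (\ref{eq:loc}), $L\geq50n$ and $n\geq2$, this gives
\begin{equation}
\label{eq:h}
\|h\|_1+\|q\|_1\leq C\big(e^{(3-3n)\tau}+e^{(1-39n)\tau}\big)\leq e^{-2\tau}.
\end{equation}
We look for an eigenfunction $w=(f_1,f_2)$ of the form
\[
f_1:=\va+\delta(v+z),\qquad f_2:=\delta\,\omega\,(1+h).
\]

\emph{Step 2: The equation on $M_2$.} By the definitions of $v$ and $b$,
\[
Bf_1=\delta\big((A+V_2-\lambda)\omega+b\big).
\]
Lemma \ref{lem:div} therefore shows that
\[
(A+V_2-\lambda)f_2-Bf_1=\delta\,\omega\,\big(q+(V_2-\lambda)h\big).
\]
By (\ref{eq:h}), $1+h$ is positive and invertible in $\A_1$. Hence, for every $(z,p)\in\mathcal B$,
\begin{equation}
\label{eq:second}
(A+V_2+\tilde p-\lambda)f_2=Bf_1,\quad\mbox{where }\tilde p:=-\frac{q+(V_2-\lambda)h}{1+h},
\end{equation}
and $\|\tilde p\|_1\leq C\lambda e^{-2\tau}$.

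\emph{Step 3: The equation on $M_1$.} We now choose $(z,p)$ such that
\begin{equation}
\label{eq:first}
(A+V_1+\delta p-\lambda)f_1=Bf_2 .
\end{equation}
As $T\va=0$, this is equivalent to
\[
Tz+p\va=S(z,p):=-Tv+B\big(\omega(1+h(z))\big)-\delta p\,(v+z).
\]
It thus suffices to find a fixed point of $\mathcal RS$ in $\mathcal B$. On this ball,
\[
\|S(z,p)\|_1\leq C\lambda^2+2\delta e^{(22n+2)\tau}\leq e^\tau .
\]
By Lemma \ref{lem:solve}, $\mathcal RS$ maps $\mathcal B$ into itself. The map $z\mapsto h(z)$ is affine, and by (\ref{eq:Bz}) its Lipschitz constant is at most $Ce^{-L\tau}$. The Lipschitz constant of $\mathcal RS$ on $\mathcal B$ is hence bounded by
\[
Ce^{11n\tau}\big(e^{-L\tau}+\delta e^{(11n+1)\tau}\big)\leq Ce^{-2\tau}<1 .
\]
The contraction principle provides the fixed point.

\emph{Step 4: Conclusion.} By (\ref{eq:matrix}), (\ref{eq:second}) and (\ref{eq:first}), the smooth function $w=(f_1,f_2)$ is an eigenfunction with eigenvalue $\lambda$ for the potential $(V_1+\delta p,V_2+\tilde p)$. It has the required form, with $H=\delta(1+h)$. Finally,
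\[
\|\delta p\|_1+\|\tilde p\|_1\leq e^{-(11n+2)\tau}+C\lambda e^{-2\tau}\rightarrow0\quad\mbox{as }\tau\rightarrow\infty. \qedhere
\]
\end{proof}

\section{Consequences of the Double Zero: Many Nodal Domains}
\label{sec:nodal}

From now on no uniformity in the eigenvalue is needed, and we can use soft perturbation arguments in the spirit of Uhlenbeck \cite{Uhl}. Fix $\lambda\in\R$ and an integer $m>\frac n2$. We call $(V,w)$ a \emph{solution} if $V\in X$ and $w$ is a nonzero element of the real eigenspace $E:=\ker(\Lambda+V-\lambda)$. By Lemma \ref{lem:ana}, $E$ is contained in $X$, and a nonzero element of $E$ does not vanish identically on either component of $M$. In particular, $w\neq0$ almost everywhere. Orthogonality always refers to $L^2(M)$.

\subsection{Deforming an Eigenfunction}

\begin{lem}[Deformation]
\label{lem:def}
Let $(V,w)$ be a solution. Consider the pairs $(W,\psi)\in X\times C^\infty(M)$ with
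\begin{equation}
\label{eq:lin}
(\Lambda+V-\lambda)\psi+Ww=0 .
\end{equation}
\begin{itemize}
\item[(i)] For each such pair and all small $\epsilon$ there are solutions $(V_\epsilon,w_\epsilon)$ with $V_\epsilon=V+\epsilon W+O(\epsilon^2)$ in $X$ and $w_\epsilon=w+\epsilon\psi+O(\epsilon^2)$ in $C(M)$.
\item[(ii)] The functions $\psi$ which occur in these pairs are dense in $C(M)$.
\end{itemize}
\end{lem}

\begin{proof}
The form $(\psi_1,\psi_2)\mapsto\int_Mw^2\psi_1\psi_2$ is positive definite on $E$. Hence for each $f\in L^2(M)$ there is a unique element $Kf$ of the finite-dimensional space $wE\subset X$ with $f-(Kf)w\perp E$. The map $K:L^2(M)\rightarrow X$ is linear and bounded. Moreover, $\Lambda+V-\lambda$ maps $H^{m+2s}\cap E^\perp$ isomorphically onto $H^m\cap E^\perp$.

(i) For $(W',\zeta)\in wE\times(H^{m+2s}\cap E^\perp)$ consider the equation
\[
(\Lambda+V+\epsilon W+W'-\lambda)(w+\epsilon\psi+\zeta)=0\mbox{ in }H^m(M).
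\]
At the origin, the derivative in $(W',\zeta)$ is $(W',\zeta)\mapsto W'w+(\Lambda+V-\lambda)\zeta$. By the preceding remarks this is an isomorphism. The derivative in $\epsilon$ vanishes by (\ref{eq:lin}). The implicit function theorem gives a solution $(W',\zeta)=O(\epsilon^2)$.

(ii) Let $\theta\in C^\infty(M)$ and $f:=(\Lambda+V-\lambda)\theta$. Fix a finite $r>\max\{2,\frac n{2s}\}$. Since $w\neq0$ almost everywhere, the space $wX$ has trivial annihilator in $L^{r'}(M)$ and is thus dense in $L^r(M)$. Choose $W_j\in X$ with $f_j:=f+W_jw\rightarrow0$ in $L^r$. After replacing $W_j$ by $W_j-Kf_j$, we may also assume that $f_j\perp E$.

Let $\zeta_j\perp E$ be the smooth solution of $(\Lambda+V-\lambda)\zeta_j=f_j$. Then $\zeta_j\rightarrow0$ in $L^2$. By (\ref{eq:symbol}), $\Lambda$ differs from $(-\D)^s$ by a smoothing operator. The Sobolev embedding and H\"older's inequality therefore give
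\[
\|\zeta_j\|_{L^\infty}\leq C\|f_j\|_{L^r}+C\|\zeta_j\|_{L^r}\leq C\|f_j\|_{L^r}+C\|\zeta_j\|_{L^2}^{\frac2r}\|\zeta_j\|_{L^\infty}^{1-\frac2r}.
\]
Thus $\zeta_j\rightarrow0$ uniformly. The pairs $(W_j,\theta-\zeta_j)$ satisfy (\ref{eq:lin}), which proves the claim.
\end{proof}

We next make the eigenvalue simple without losing track of the given eigenfunction.

\begin{lem}[Simplicity]
\label{lem:simple}
Every solution is a limit in $X\times C(M)$ of solutions for which $\lambda$ is simple.
\end{lem}

\begin{proof}
In a given open neighbourhood of the original solution, choose a solution $(V,w)$ for which $\dim E$ is minimal. We show that $\dim E=1$.

Let $W\in X$ be orthogonal to $wE$. Then $Ww\perp E$, so (\ref{eq:lin}) can be solved for $\psi$, and Lemma \ref{lem:def} gives solutions $(V_\epsilon,w_\epsilon)$. Let $\Pi_\epsilon$ be the spectral projection of $\Lambda+V_\epsilon$ for a small fixed interval around $\lambda$. For small $\epsilon$ its rank is $\dim E$, and it converges to the projection onto $E$. By minimality, its range is $\ker(\Lambda+V_\epsilon-\lambda)$. For $\psi_1,\psi_2\in E$ we infer
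\[
0=\big((\Lambda+V_\epsilon-\lambda)\Pi_\epsilon\psi_1,\psi_2\big)_{L^2}=\big((V_\epsilon-V)\Pi_\epsilon\psi_1,\psi_2\big)_{L^2}.
\]
Dividing by $\epsilon$ and passing to the limit gives $\int_MW\psi_1\psi_2=0$. We may take for $W$ the component of $\psi_1\psi_2\in X$ which is orthogonal to $wE$. This shows that $\psi_1\psi_2\in wE$.

Hence the continuous functions $\psi/w$, $\psi\in E$, form a finite-dimensional algebra on $\{w\neq0\}$. Each of them satisfies a polynomial equation with constant coefficients and is therefore locally constant. By analyticity, for each $\psi\in E$ there is a constant $\kappa$ with $\psi-\kappa w=0$ on $M_1$. Lemma \ref{lem:ana} then implies $\psi=\kappa w$ on $M$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

\begin{proof}
For an integer $N\geq2$ let $\mathcal S_N$ be the set of $w\in C(M)$ with the following properties on $M_2$, for $j=0,\dots,N-1$:
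\[
w>0\mbox{ on }\{x_1=\tfrac{2\pi j}N\},\qquad w\big(\tfrac{(2j+1)\pi}N,0,\dots,0\big)<0 .
\]
This set is open in $C(M)$. The $N$ hypersurfaces separate the $N$ points from each other, so each $w\in\mathcal S_N$ has at least $N$ nodal domains.

For $l\in\N$ let $\mathcal O_l$ be the set of $V\in X$ for which $\Lambda+V$ has a simple eigenvalue $\lambda>l$ with an eigenfunction in $\mathcal S_N$, for some $N>F(\lambda)$.

\emph{Step 1: $\mathcal O_l$ is open.} The operator $\Lambda+V:H^{m+2s}\rightarrow H^m$ depends continuously on $V\in X$. Hence a simple eigenvalue stays simple and varies continuously, and a suitably normalized eigenfunction varies continuously in $C(M)$.

\emph{Step 2: $\mathcal O_l$ is dense.} By Proposition \ref{prop:double}, any nonempty open subset of $X$ contains a potential $V$ with an eigenvalue $\lambda>l$ and an eigenfunction $w$ such that
\[
w\geq0\mbox{ on }M_2,\qquad w=0\mbox{ on }M_2\cap\{y=0\}.
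\]
Only now we choose an integer $N>\max\{1,F(\lambda)\}$. By Lemma \ref{lem:def}(ii) there is a pair $(W,\psi)$ satisfying (\ref{eq:lin}) with $|\psi-\cos(Nx_1)|\leq\frac12$ on $M_2$. Let $(V_\epsilon,w_\epsilon)$, $\epsilon>0$, be the corresponding solutions. On the hypersurfaces $\{x_1=2\pi j/N\}$ we have $w_\epsilon\geq\frac\epsilon2-C\epsilon^2$. Since $n\geq2$, the $N$ points in the definition of $\mathcal S_N$ lie on $\{y=0\}$, and there $w_\epsilon\leq-\frac\epsilon2+C\epsilon^2$. Thus $w_\epsilon\in\mathcal S_N$ for small $\epsilon$. By Lemma \ref{lem:simple}, a further arbitrarily small change makes $\lambda$ simple and keeps the eigenfunction in $\mathcal S_N$.

By Baire's theorem, $\bigcap_l\mathcal O_l$ is a dense $G_\delta$ set. Its elements have the claimed property.
\end{proof}

\section{The Steklov Problem}
\label{sec:Stek}

We remove the potential by a ground state transformation and then realize the resulting weight as the length of an additional circle.

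\begin{proof}[Proof of Corollary \ref{cor:Steklov}]
Let $s=\frac12$. We take $n=d-2$ for (i) and $n=d-1$ for (ii). Choose a continuous $F$ with $F(\lambda)\geq N_k$ whenever $k\leq e^\lambda$. Let $V$ be a potential from Proposition \ref{prop:main} with small norm $\|V\|_X$.

\emph{Step 1: The ground state.} The operator $\Lambda$ is nonnegative and its kernel consists of the constants. The lowest eigenvalue $\mu$ of $\Lambda+V$ thus satisfies $|\mu|\leq\|V\|_{L^\infty}$. Write a corresponding eigenfunction as $\kappa+\zeta$ with $\kappa\in\R$ and $\zeta\perp1$. By Lemma \ref{lem:ana} we have $\zeta\in X$, and $\Lambda\zeta=(\mu-V)(\kappa+\zeta)$. The explicit symbol shows that $\Lambda^{-1}$ is bounded on $X\cap1^\perp$. Hence
\[
\|\zeta\|_X\leq C\|V\|_X(|\kappa|+\|\zeta\|_X).
\]
It follows that $\kappa\neq0$. Normalizing $\kappa=1$, we get $\|\zeta\|_X\leq C\|V\|_X$.

Let $\gamma$ be the harmonic extension of $1+\zeta$. Its Fourier series converges on a fixed complex neighbourhood of $\T^n\times[0,L]$, where $|\gamma-1|\leq C\|V\|_X$. In particular, $\gamma$ is positive and analytic up to the boundary.

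\emph{Step 2: The drift.} For any function $U$ and $u:=U/\gamma$ we have
\[
\nabla\cdot\gamma^2\nabla u=\gamma\D U\mbox{ in the cylinder},\qquad\gamma\,\p_\nu u=\p_\nu U+(V-\mu)U\mbox{ on }M.
\]
Division by $\gamma$ therefore identifies the $\lambda$-eigenspace of $\Lambda+V$ with the space of solutions of
\begin{equation}
\label{eq:weighted}
\nabla\cdot\gamma^2\nabla u=0,\qquad\p_\nu u=\sigma u,\qquad\sigma=\lambda-\mu .
\end{equation}
It preserves the nodal domains. Problem (\ref{eq:weighted}) is the one in (ii), with $\phi=2\log\gamma$.

\emph{Step 3: The metric.} On $\T^n\times[0,L]\times\T$, with last coordinate $\vartheta$, consider the analytic metric
\[
g:=|dx|^2+dt^2+\ell^2\gamma^4d\vartheta^2,\qquad\ell>0 .
\]
Its unit normal at the boundary is $\pm\p_t$, and
\[
\D_gu=\gamma^{-2}\nabla\cdot\gamma^2\nabla u+\ell^{-2}\gamma^{-4}\p_\vartheta^2u,
\]
where $\nabla$ acts in $(x,t)$. The Steklov problem splits according to the Fourier modes $e^{ij\vartheta}$. For $j=0$ it is (\ref{eq:weighted}), and taking the product with $\T$ does not change the number of nodal domains. For $j\neq0$ its Rayleigh quotient is
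\[
\frac{\int\gamma^2|\nabla u|^2+j^2\ell^{-2}\gamma^{-2}|u|^2\,dx\,dt}{\int_M\gamma^2|u|^2\,dx}.
\]
By the min-max principle, each eigenvalue with $j\neq0$ is a strictly decreasing function of $\ell$. So for all $\ell$ outside a countable set, none of them is an eigenvalue of (\ref{eq:weighted}). We fix such an $\ell$ close to one.

\emph{Step 4: The index.} In both cases we have found arbitrarily large simple eigenvalues $\sigma_k=\lambda-\mu$ with $\mathcal N(w_k)>F(\lambda)$. A min-max comparison with the flat cylinder gives $k\leq C(1+\sigma_k)^{d-1}$. Hence $k\leq e^\lambda$ for large $\lambda$, and so $\mathcal N(w_k)\geq N_k$.
\end{proof}

\section{Appendix}

\subsection{The Symbol}

\begin{lem}
\label{lem:symbol}
The map (\ref{eq:GDN}) has the form (\ref{eq:matrix}). The function $A$ is strictly increasing on $[0,\infty)$, and (\ref{eq:symbol}) holds.
\end{lem}

\begin{proof}
For the frequency $r=|\xi|$ the extension problem reads $(af')'=r^2af$ on $(0,L)$. Its symmetry about $t=\frac L2$ gives (\ref{eq:matrix}). Integration by parts shows that
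\[
A(r)=c_s\min\Big\{\int_0^La\,(f'^2+r^2f^2)\,dt:\ f(0)=1,\ f(L)=0\Big\},
\]
which is strictly increasing in $r$. Also $A(0)=B(0)=c_s(\int_0^La^{-1}dt)^{-1}>0$.

For $r>0$ we use standard formulas for the modified Bessel functions \cite[Chapter 10]{OLBC}. On $(0,\frac L2)$ the equation is solved by $f(t)=(rt)^s(K_s(rt)+\kappa I_s(rt))$. From $K_s=\frac\pi{2\sin\pi s}(I_{-s}-I_s)$ and the power series of $I_{\pm s}$ we obtain
\[
-\frac{c_s}{f(0)}\lim_{t\rightarrow0}af'=r^{2s}\Big(1-\frac{2\sin\pi s}\pi\kappa\Big).
\]
This number equals $A+B$ if $f(\frac L2)=0$, and it equals $A-B$ if $f'(\frac L2)=0$. Put $\kappa_\alpha:=K_\alpha(\frac{Lr}2)/I_\alpha(\frac{Lr}2)$. The two conditions mean $\kappa=-\kappa_s$ and $\kappa=\kappa_{s-1}$, respectively. Therefore
\[
B(r)=\frac{\sin\pi s}\pi r^{2s}(\kappa_s+\kappa_{s-1}),\qquad A(r)-r^{2s}=\frac{\sin\pi s}\pi r^{2s}(\kappa_s-\kappa_{s-1}).
\]
For $\alpha>-1$ we have $\kappa_\alpha>0$ and $\kappa_\alpha\sim\pi e^{-Lr}$ as $r\rightarrow\infty$. This proves (\ref{eq:symbol}).
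\end{proof}

\subsection{Analyticity}

\begin{lem}
\label{lem:ana}
Let $V\in X$ and let $w\in H^{2s}(M)$ be a real solution of $(\Lambda+V)w=\lambda w$. Then $w\in X$. If $w$ vanishes identically on $M_1$ or on $M_2$, then $w=0$.
\end{lem}

\begin{proof}
By iteration in the Sobolev scale, $w$ is smooth. For large $R$ we have
\[
w=P_Rw-(\Lambda-\lambda)^{-1}(1-P_R)(Vw),
\]
and the matrix symbol of $(\Lambda-\lambda)^{-1}(1-P_R)$ tends to zero uniformly as $R\rightarrow\infty$. We apply the $\|\cdot\|_0$ version of (\ref{eq:Young}) on each component, with the bounded weight $m(\xi)=e^{\min\{|\xi|,K\}}$. For some $R$ independent of $K$ this gives
\[
\|m(D)w\|_0\leq\|P_Rw\|_1+\tfrac12\|m(D)w\|_0 .
\]
Absorbing the last term and letting $K\rightarrow\infty$ shows that $w\in X$.

If one component of $w$ vanishes, then by (\ref{eq:matrix}) the other one lies in the kernel of $B$. This kernel is trivial by (\ref{eq:symbol}).
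\end{proof}

\end{document}
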